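\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\lk}{\mathrm{lk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\title[Non-simple abelian fourfolds]{Failure of the integral Hodge conjecture for non-simple abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
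We decide the integral Hodge conjecture for a very general principally polarized abelian fourfold containing an abelian subvariety of given dimension and polarization type: it holds if and only if the type is odd. In particular, it fails in degree $4$ for a fourfold isogenous to a product of two independently very general abelian surfaces. This answers a question of Engel, Hotchkiss, Kemboi, Marquand, Perry and Schreieder.

We also show that a very general abelian threefold with a polarization of type $(1,1,2)$ is not a direct summand of a product of Jacobians. The obstruction in both results is a linking number between a cycle and a real $3$-torus, which is constant in moduli and tends to zero at a cusp.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The integral Hodge conjecture holds for complex abelian varieties of dimension at most three, by Grabowski \cite{Gra04}. In dimension four, the rational Hodge conjecture is a theorem of Markman \cite{Mar25}. The integral statement was disproved in dimension four and higher by Engel, de Gaay Fortman and Schreieder, using multivariable degenerations and regular matroids. We recall their result.

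\begin{theorem}[{\cite[Theorem 1.1]{EGFS25}}]\label{thm_EGFS}
Let $(X,\theta)$ be a very general principally polarized abelian variety of dimension $g\ge 4$. For $2\le c\le g-1$, every algebraic class in $H^{2c}(X,\Z)$ is an even multiple of $\theta^c/c!$.
\end{theorem}

These varieties are simple. A non-simple fourfold, on the other hand, is isogenous to a product of varieties that satisfy the integral Hodge conjecture, and one can ask whether it inherits this property. The following is Problem 32 in the list of Engel, Hotchkiss, Kemboi, Marquand, Perry and Schreieder \cite{EHK26}.

\begin{question}\label{question}
Let $Q$ be isogenous to a product of two independently very general polarized abelian surfaces. Is every integral Hodge class in $H^4(Q,\Z)$ algebraic?
\end{question}

The matroid criterion of \cite{EGFS25} does not apply here. It requires a degeneration whose vanishing cycles form a regular matroid that is not cographic. In a family of non-simple fourfolds, each vanishing cycle lies in one of the two isogeny factors. The matroid is then a direct sum of regular matroids of rank at most three, so it is cographic.

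To state the results, fix $g=a+b$ with $1\le a\le b$, and a type $\delta=(d_1,\dots,d_a)$ with $d_i\mid d_{i+1}$. Let $\cN_{g,\delta}\subset\mathcal A_g$ be the locus of principally polarized abelian varieties $(Q,\theta)$ containing an abelian subvariety of dimension $a$ on which $\theta$ has type $\delta$. It is irreducible, and its very general member is isogenous to a product of independently very general abelian varieties of dimensions $a$ and $b$. We call $\delta$ \emph{even} or \emph{odd} according to the parity of $d_a$.

\subsection{Positive results}
On a very general member of $\cN_{4,\delta}$, the question in degree $4$ comes down to one class.

\begin{theorem}\label{thm_odd}
Let $(Q,\theta)$ be a very general member of $\cN_{4,\delta}$. The integral Hodge classes in $H^4(Q,\Z)$ are generated by algebraic classes and $\theta^2/2$. If $\delta$ is odd, then the integral Hodge conjecture holds for $Q$ in all degrees.
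\end{theorem}

\subsection{Negative results}
Our main result shows that the parity assumption is necessary.

\begin{theorem}\label{thm_main}
Let $g\ge4$, let $\delta$ be even, and let $(Q,\theta)$ be a very general member of $\cN_{g,\delta}$. Then neither $\theta^2/2$ nor $\theta^{g-1}/(g-1)!$ is algebraic. If $g=4$, the algebraic classes have index exactly $2$ among the integral Hodge classes of degree $4$.
\end{theorem}

\begin{corollary}\label{cor_question}
Question \ref{question} has a negative answer. More precisely, let $(A',B')$ be a very general pair of principally polarized abelian surfaces. Then $A'\times B'$ satisfies the integral Hodge conjecture, but it is isogenous to a principally polarized fourfold on which $\theta^2/2$ is not algebraic.
\end{corollary}

The smallest examples are quotients of a product of two $(1,2)$-polarized surfaces by $(\Z/2)^2$. Algebraicity is preserved under specialization, so Theorem \ref{thm_main} also implies the case $c=2$ of Theorem \ref{thm_EGFS}. Our proof does not use that theorem.

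\subsection{Direct summands of Jacobians}
Voisin \cite{Voi22}, building on work of Beckmann and de Gaay Fortman \cite{BdGF23}, proved that an abelian variety $B$ is a direct summand of a product of Jacobians if and only if $B\times\widehat B$ satisfies the integral Hodge conjecture for curve classes. The first varieties without this property were found in \cite{EGFS25}, and they have dimension at least four. We show that examples exist in dimension three.

\begin{theorem}\label{thm_summand}
Let $B$ be a very general abelian variety of dimension $b\ge 3$ with a polarization of type $(d_1,\dots,d_b)$, where $d_b/d_1$ is even. Let $\eta$ be the class of the Poincar\'e bundle. Then $\eta^2/2\in H^4(B\times \widehat B,\Z)$ is not algebraic, and $B$ is not a direct summand of a product of Jacobians.
\end{theorem}

\subsection{The obstruction}
Let $Z$ be a cycle of codimension two on an abelian variety, and let $T$ be a real $3$-dimensional subtorus such that the Pontryagin product $Z*T$ bounds. The volume that it bounds is a number $\lk(Z,T)\in\R/\Z$. For certain tori, which we call admissible, we prove two facts about this number when $Z$ moves over a cover of the moduli space.
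\begin{enumerate}
\item It is constant, because twice this number is a coordinate of a normal function which is forced to be torsion.
\item It tends to zero at a cusp where $T$ shrinks.
\end{enumerate}
So it vanishes for every admissible $T$. We then exhibit nine admissible tori, shrinking at different cusps, with a signed sum $C$ that bounds. The number $\lk(Z,C)$ depends only on the class of $Z$, and it equals $\frac12$ for the class $\theta^2/2$.

Several ingredients are classical. The linking number is closely related to Harris's harmonic volume \cite{Har83} and to differential characters \cite{CS85}. The idea that the Abel--Jacobi map of a very general variety constrains the cohomology classes of its cycles is due to Griffiths and Harris \cite{GH85}. Step (1) follows the method of Green and Voisin \cite{Gre89}, \cite[Chapter 7]{Voi03}; see also Nori \cite{Nor93}. Arapura, Greer and Zhang \cite{AGZ26} compare several degenerations of one family through a locally constant invariant, in their case the transcendental lattice.

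\subsection{Additional questions}
We do not know whether every abelian surface is a direct summand of a product of Jacobians, since step (1) breaks down for $b=2$ in Theorem \ref{thm_summand}. It would also be interesting to decide the integral Hodge conjecture for those fourfolds in Question \ref{question} that have no principal polarization. Theorem \ref{thm_criterion} gives a necessary condition for them.

\subsection*{Outline}
Section \ref{sec_prelim} collects known facts and describes the lattice of $\cN_{g,\delta}$. Theorem \ref{thm_odd} is proved in Section \ref{sec_odd}. In Section \ref{sec_link} we define and estimate the linking number, and in Section \ref{sec_constant} we study its variation. We prove Theorem \ref{thm_main} in Section \ref{sec_failure} and Theorem \ref{thm_summand} in Section \ref{sec_another}. Appendix \ref{sec_appendix} contains a lemma on flat sections over Siegel space.

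\section{Preliminaries}\label{sec_prelim}

\subsection{Divided squares}
We write an abelian variety as $X=V_\R/U$, where $U$ is a lattice and $V=U\otimes\Q$. Classes in $H^k(X,\Z)$ are integral alternating $k$-forms on $U$. For a $2$-form $\theta$, put $\theta^{[k]}=\theta^k/k!$. Then
\[
\theta^{[2]}(x_1,x_2,x_3,x_4)=\theta(x_1,x_2)\theta(x_3,x_4)-\theta(x_1,x_3)\theta(x_2,x_4)+\theta(x_1,x_4)\theta(x_2,x_3)
\]
and
\begin{equation}\label{eqn_sum}
(\theta\pm\theta')^{[2]}=\theta^{[2]}\pm\theta\theta'+\theta'^{[2]}.
\end{equation}
If $\theta$ is a divisor class, then $2\theta^{[2]}$ is algebraic. Hence $\theta^{[2]}$ is algebraic as soon as an odd multiple of it is. We use the following known facts.
\begin{itemize}
\item[(F1)] Let $z$ be an integral class that is invariant in a smooth projective family over a smooth connected variety. Then $z$ is algebraic on every fiber, or it is not algebraic on the very general fiber. This follows from the properness and countability of the components of the relative Hilbert scheme.
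\item[(F2)] If $\theta$ is the principal polarization of a product of Jacobians, then $\theta^{[2]}$ is algebraic, by Poincar\'e's formula and \eqref{eqn_sum}. Every principally polarized abelian variety of dimension at most three is such a product \cite{OU73}.
\item[(F3)] On a principally polarized abelian fourfold, $2\theta^{[3]}$ is algebraic. Indeed, the general one is a Prym variety and this is the class of the Abel--Prym curve \cite[Chapter 12]{BL04}, so (F1) applies.
\item[(F4)] Let $(X,\theta)$ be principally polarized of dimension $g$, with $\theta^{[g-1]}$ algebraic. Then every integral Hodge class of degree $2g-2$ is algebraic, and so is $\theta^{[2]}$ \cite[Theorem 1.1]{BdGF23}.
\end{itemize}

\subsection{Non-simple abelian varieties}\label{subsec_lattice}
Let $M=\Z^2$, with determinant form $\omega$ and standard basis $u_1,u_2$. Put $u_3=-u_1-u_2$ and read indices modulo $3$, so that
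\begin{equation}\label{eqn_u}
u_1+u_2+u_3=0,\qquad u_i\wedge u_{i+1}=u_1\wedge u_2 .
\end{equation}
For $n\ge1$, let $U(n)=\alpha(M)\oplus\gamma(M)$ be the sum of two copies of $M$, with the unimodular alternating form
\[
\theta(\alpha(u),\alpha(v))=n\,\omega(u,v),\qquad \theta(\alpha(u),\gamma(v))=\omega(u,v),\qquad \theta(\gamma(u),\gamma(v))=0.
\]
The orthogonal complement of $\alpha(M)$ is $\beta(M)$, where $\beta=n\gamma-\alpha$. We have $\theta(\gamma(u),\beta(v))=-\omega(u,v)$.

With $H$ the unimodular symplectic plane, consider the orthogonal sum
\[
U=U(d_1)\oplus\dots\oplus U(d_a)\oplus H^{b-a}.
\]
Let $V_A\subset V$ be spanned by the sublattices $\alpha(M)$, and let $V_B=V_A^\perp$. Write $\theta=\theta_A+\theta_B$ accordingly. On $U(n)$ we have $\theta_A(\gamma(u),\gamma(v))=\omega(u,v)/n$.

Let $\fh_A$ and $\fh_B$ be the Siegel spaces of $V_A$ and $V_B$. A point $t\in \fh_A\times\fh_B$ makes $V_\R/U$ a principally polarized abelian variety $X_t$, with complementary subvarieties $A_t$ and $B_t$, and $\theta$ has type $\delta$ on $A_t$. The locus $\cN_{g,\delta}$ is irreducible of codimension $ab$ \cite{Deb88}, \cite[Section 4]{Bor13}. By comparing dimensions, its very general member is $X_t$ for a very general $t$.

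\begin{notation}\label{notation}
Assume $b\ge2$ and put $n=d_a$. We write $\alpha_i,\beta_i,\gamma_i$ for the images of $u_i$ in the last block $U(n)$. We also fix vectors
\[
e\in U,\qquad f\in U\cap V_B,\qquad \theta(e,f)=1,
\]
in another summand of $U$. If $b>a$, take a symplectic basis of a copy of $H$. If $a=b$, take $e=\gamma(u_2)$ and $f=\beta(u_1)$ in the first block. Note that $\theta_A(e,f)=0$.
\end{notation}

\section{The integral Hodge conjecture for odd types}\label{sec_odd}

In this section we prove Theorem \ref{thm_odd}. The form $\psi=n\theta_A$ is integral, because every $d_i$ divides $n$. So it is a divisor class on each $X_t$.

\begin{proposition}\label{prop_lattice}
Let $g=4$ and let $t$ be very general. The integral Hodge classes in $H^4(X_t,\Z)$ are generated by $\theta^{[2]}$, $\theta\psi$ and, if $a=2$, the class $[B_t]$.
\end{proposition}

\begin{proof}
The Hodge group of $X_t$ is $\Sp(V_A)\times\Sp(V_B)$, so the rational Hodge classes are polynomials in $\theta_A$ and $\theta_B$. If $a=2$, then $[B_t]$ is the pullback of the point class of $X_t/B_t$. It is primitive and proportional to $\theta_A^2$. Thus an integral Hodge class can be written as
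\[
z=r_1\theta^{[2]}+r_2\theta\psi+r_3[B_t],\qquad r_i\in\Q,
\]
where the last term is omitted if $a=1$. For $x,y$ in the last block,
\[
z(x,y,e,f)=r_1\theta(x,y)+r_2\psi(x,y).
\]
The choices $(x,y)=(\gamma_2,\beta_1)$ and $(\gamma_1,\gamma_2)$ give $r_1\in\Z$ and $r_2\in\Z$. Then $r_3\in\Z$ by primitivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_odd}]
The first statement follows from Proposition \ref{prop_lattice}. Suppose that $\delta$ is odd. The addition map $\pi:A_t\times B_t\to X_t$ has odd degree $(d_1\cdots d_a)^2$. The restriction of $\theta$ to either factor is pulled back from a principal polarization on an isogenous variety of dimension at most three. By (F2) and \eqref{eqn_sum}, the class $\pi^*\theta^{[2]}$ is algebraic. Its pushforward is an odd multiple of $\theta^{[2]}$, so $\theta^{[2]}$ is algebraic.

This settles degree $4$. Moreover $3\theta^{[3]}=\theta\cdot\theta^{[2]}$ is algebraic, so $\theta^{[3]}$ is algebraic by (F3). Degree $6$ now follows from (F4), and degree $2$ is the Lefschetz $(1,1)$ theorem.
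\end{proof}

\section{Linking numbers on a torus}\label{sec_link}

In this section $X=V_\R/U$ is an oriented real torus of dimension $2g$. We identify $\bigwedge^{2g}U$ with $\Z$, and let $\mu$ be the invariant volume form of total volume $1$.

\subsection{Pontryagin products}
By a chain we mean an integral current. These compute $H_*(X,\Z)$ \cite[Section 4.4]{Fed69}. Integrating invariant forms over a $p$-chain $P$ gives an element $[P]\in\bigwedge^pV_\R$. If $P$ is a cycle, this is its homology class in $\bigwedge^pU$. The Pontryagin product $P*P'$ is the image of $P\times P'$ under addition, and
\[
[P*P']=[P]\wedge[P'],\qquad \partial(P*P')=\partial P*P'+(-1)^pP*\partial P'.
\]
For $x\in U$, let $\ell(x)$ be the loop $r\mapsto rx$, $0\le r\le1$, and set
\[
T(x_1,x_2,x_3)=\ell(x_1)*\ell(x_2)*\ell(x_3).
\]
This cycle is zero or a multiple of an oriented subtorus. It depends only on its class $x_1\wedge x_2\wedge x_3$.

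Fix an integral $4$-form $z$ on $U$. For a $3$-cycle $C=\partial\Pi$, the number
\begin{equation}\label{eqn_chi}
\chi(C)=z([\Pi])\in\R/\Z
\end{equation}
does not depend on $\Pi$. Since $\R/\Z$ is divisible, we can extend $\chi$ to a homomorphism on all $3$-cycles. We choose such an extension and abbreviate $\chi(T(x_1,x_2,x_3))$ to $\chi(x_1,x_2,x_3)$.

\begin{lemma}\label{lemma_chi}
The value $\chi(x_1,x_2,x_3)$ depends only on $x_1\wedge x_2\wedge x_3$, and $\chi(kx_1,x_2,x_3)=k\chi(x_1,x_2,x_3)$ for $k\in\Z$. Moreover,
\begin{equation}\label{eqn_cocycle}
\chi(x+x',y,w)=\chi(x,y,w)+\chi(x',y,w)+\tfrac12z(x,x',y,w).
\end{equation}
In particular, if $x_1+x_2+x_3=0$, then
\begin{equation}\label{eqn_three}
\textstyle\sum_{i=1}^3\chi(x_i,y,w)=\tfrac12z(x_1,x_2,y,w).
\end{equation}
\end{lemma}

\begin{proof}
The first two statements hold for the cycles $T$ themselves. The triangle $\Delta$ with vertices $0,x,x+x'$ has boundary $\ell(x)+\ell(x')-\ell(x+x')$ in $X$, and $[\Delta]=\frac12x\wedge x'$. Applying \eqref{eqn_chi} to $\Delta*\ell(y)*\ell(w)$ gives \eqref{eqn_cocycle}. The sign of the last term does not matter modulo $\Z$.
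\end{proof}

\subsection{The linking number}
Let $Z$ be a cycle of real codimension $4$ with Poincar\'e dual class $z$, so that $z(w)=[Z]\wedge w$ for $w\in\bigwedge^4V_\R$.

\begin{definition}
Let $C$ be a $3$-cycle with $[Z]\wedge[C]=0$. Choose a $2g$-chain $W$ with $\partial W=Z*C$, and set
\[
\lk(Z,C)=\int_W\mu\ \in\R/\Z .
\]
\end{definition}

Two choices of $W$ differ by a multiple of $X$, so this is well defined. It is additive in $Z$ and in $C$.

\begin{lemma}\label{lemma_lk}
The linking number has the following properties.
\begin{enumerate}
\item If $C$ bounds, then $\lk(Z,C)=\chi(C)$.
\item If $Z=\partial\Xi$, then $\lk(Z,C)=[\Xi]\wedge[C]$.
\item If $T=T(x_1,x_2,x_3)$ and $[Z]\wedge[T]=0$, then $\lk((-1)_*Z,T)=-\lk(Z,T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take $W=Z*\Pi$, where $C=\partial\Pi$. For (2) take $W=\Xi*C$. For (3), multiplication by $-1$ preserves $\mu$ and sends $T$ to $-T$.
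\end{proof}

The next estimate says that a small torus has a small linking number.

\begin{proposition}\label{prop_estimate}
Let $v_1,\dots,v_{2g}$ be a basis of $U$, and let $T=T(x_1,x_2,x_3)$ satisfy $[Z]\wedge[T]=0$. For any flat metric on $X$,
\[
\operatorname{dist}\big(\lk(Z,T),\Z\big)\le\frac{\operatorname{mass}(Z)}{\operatorname{vol}(X)}\,|x_1||x_2||x_3|\sum_{k=1}^{2g}|v_k|.
\]
\end{proposition}

\begin{proof}
A chain $W$ with $\partial W=Z*T$ is given by an integrable, integer-valued function $I$ on $X$. The linking number is its mean $\bar I=\int_XI\mu$. For a smooth function $\varphi$ and a vector $v$, we have
\[
\int_XI\,(\partial_v\varphi)\,\mu=\int_{Z*T}\varphi\,\iota_v\mu
=\pm\int_{[0,1]^3}\Big(\int_{x\in Z}\varphi\big(x+\textstyle\sum r_ix_i\big)\,\iota_{x_1}\iota_{x_2}\iota_{x_3}\iota_v\mu\Big)\,dr .
\]
The absolute value of the right side is at most $\kappa|v|\sup|\varphi|$, where
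\[
\kappa=|x_1||x_2||x_3|\operatorname{mass}(Z)/\operatorname{vol}(X).
\]
So $\partial_vI$ is a measure of total variation at most $\kappa|v|$. It follows that $\|I(\cdot+rv)-I\|_1\le\kappa|v|$ for $0\le r\le1$, where the norm is taken with respect to $\mu$.

Every $y\in X$ has the form $\sum r_kv_k$ with $0\le r_k\le1$. Hence $\|I(\cdot+y)-I\|_1\le\kappa\sum|v_k|$, and averaging over $y$ gives $\|\bar I-I\|_1\le\kappa\sum|v_k|$. Since $I$ takes integer values, $|\bar I-I|\ge\operatorname{dist}(\bar I,\Z)$ almost everywhere.
\end{proof}

\section{Admissible tori and constant normal functions}\label{sec_constant}

\subsection{Two families}
Let $(V_A,\theta_A)$ and $(V_B,\theta_B)$ be rational symplectic spaces of dimensions $2a$ and $2b$. We treat two cases together.
\begin{itemize}
\item[(I)] $V=V_A\oplus V_B$, $G=\Sp(V_A)\times\Sp(V_B)$ and $D=\fh_A\times\fh_B$, with $1\le a\le b$ and $a+b\ge4$.
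\item[(II)] $V=V_B\oplus V_B^\vee$, $G=\Sp(V_B)$ and $D=\fh_B$, with $b\ge3$. We give $V_B^\vee$ the symplectic form and complex structures of $V_B$ through $x\mapsto\theta_B(x,\cdot)$.
\end{itemize}
Let $\theta$ be the sum of the forms on the two summands, and let $U\subset V$ be any lattice, of rank $2g$. A point $t\in D$ gives a complex structure $J_t$ on the fixed torus $X=V_\R/U$. The resulting abelian variety $X_t$ is polarized by a multiple of $\theta$, and carries the flat K\"ahler metric $|x|_t^2=\theta(x,J_tx)$.

Let $\Gamma\subset G(\Q)$ be a product of principal congruence subgroups of sufficiently divisible level. The $X_t$ form a projective abelian scheme over the smooth quasi-projective variety $\Sigma=\Gamma\backslash D$.

\begin{definition}\label{def_admissible}
A triple $(x_1,x_2,x_3)$ in $U$, or the torus $T(x_1,x_2,x_3)$, is \emph{admissible} if
\begin{itemize}
\item in case (I): $x_1\in V_A$, $x_3\in V_B$, and $\theta(x_1,x_2)=\theta(x_2,x_3)=0$;
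\item in case (II): $x_1,x_2\in V_B$, $\theta_B(x_1,x_2)=0$, and $x_3\in\Q\cdot\theta_B(x_1,\cdot)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lemma_admissible}
Let $(x_1,x_2,x_3)$ be admissible.
\begin{enumerate}
\item For a basis $v_k$ of $U$, the infimum of $|x_1|_t|x_2|_t|x_3|_t\sum|v_k|_t$ over $t\in D$ is zero.
\item If $z$ is a $G$-invariant $4$-form, then $z(x_1,x_2,x_3,\cdot)=0$.
\item The class $x_1\wedge x_2\wedge x_3$ lies in a sum of absolutely irreducible subrepresentations $K\subset\bigwedge^3V$ of the following kind. One can write $G=G'\times G''$ and $K=K'\otimes K''$, where $G'=\Sp_{2m}$ and $K'$ has highest weight $(\lambda_1,\dots,\lambda_m)\ne0$ with $\lambda_m=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (I), the $x_i$ lie in a sum $L$ of Lagrangian subspaces of $V_A$ and $V_B$. In case (II), they lie in the sum $L$ of a Lagrangian subspace of $V_B$ and its image in $V_B^\vee$. In both cases there is a one-parameter subgroup $\rho(y)$ of $G$ acting by $y^{-1}$ on $L$ and by $y$ on a complement. Fix $t_0\in D$ and let $t=\rho(y)^{-1}t_0$, so that $|x|_t=|\rho(y)x|_{t_0}$. The product in (1) is then $O(y^{-2})$ as $y\to\infty$. Likewise, $z(x_1,x_2,x_3,v)=z(\rho(y)x_1,\dots,\rho(y)v)$ tends to zero, which gives (2).

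For (3), write $\bigwedge^2_0$ for the primitive part of $\bigwedge^2$. In case (I), the class lies in
\[
\textstyle\big(V_A\otimes\bigwedge^2_0V_B\big)\oplus\big(\bigwedge_0^2V_A\otimes V_B\big).
\]
For the first summand, take $K'=V_A$ if $a\ge2$. If $a=1$, then $b\ge3$, and we take $K'=\bigwedge^2_0V_B$. The second summand is zero if $a=1$, and otherwise we take $K'=V_B$. In case (II), the class is a multiple of $(x_1\wedge x_2)\otimes x_1$. It lies in the irreducible summand of $\bigwedge^2V_B\otimes V_B$ with highest weight $(2,1,0,\dots,0)$, and we take $G''$ trivial.
\end{proof}

\subsection{Normal functions}
Let $S$ be a connected finite \'etale cover of a dense Zariski open subset of $\Sigma$, and let $\tilde S$ be its universal cover. There is a local isomorphism $\tilde S\to D$. Its image is the preimage of that open subset, so it is dense. A family of cycles over $S$ gives cycles on the fixed torus $X$, indexed by $s\in\tilde S$.

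Let $F_s\subset V_\C$ be the kernel of the projection to the Lie algebra of $X_s$. The Hodge filtration on $H_3(X,\C)=\bigwedge^3V_\C$ begins with
\[
\textstyle F^0_s=\bigwedge^3F_s\ \subset\ F^{-1}_s=\bigwedge^2F_s\wedge V_\C ,
\]
and $H_3(X,\C)=F_s^{-1}\oplus\overline{F_s^{-1}}$. The annihilators of $F^0_s$ and $F_s^{-1}$ are $F^1H^3$ and $F^2H^3$.

Let $Y_s$ be an algebraic family over $S$ of homologically trivial cycles of codimension two. Its Abel--Jacobi image lifts over $\tilde S$ to a holomorphic family of linear forms $\nu_s$ on $F_s^{-1}$. Griffiths' horizontality theorem \cite[Section 7.2]{Voi03} says that
\begin{equation}\label{eqn_horizontal}
d\big(\nu(w)\big)=\nu(dw)
\end{equation}
for every local holomorphic section $w$ of $F^0$. Let $\nu^\R_s$ be the unique real linear form on $H_3$ that extends $\nu_s$. The Abel--Jacobi map is given by integrating invariant forms over a chain with boundary $Y_s$. So Lemma \ref{lemma_lk}(2) gives, with a universal sign,
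\begin{equation}\label{eqn_AJ}
\lk(Y_s,C)=\pm\nu_s^\R([C])\pmod\Z .
\end{equation}

\begin{proposition}\label{prop_constant}
If $T$ is admissible, then $\lk(Y_s,T)$ is constant on $\tilde S$.
\end{proposition}

\begin{proof}
By \eqref{eqn_AJ}, it suffices to show that $\nu_s^\R|_K$ is constant for each $K=K'\otimes K''$ as in Lemma \ref{lemma_admissible}(3). Write $D=D'\times D''$ and $\Gamma=\Gamma'\times\Gamma''$ accordingly. The subspace $K$ is a subvariation of Hodge structure, and $F^0K=F^0K'\otimes F^0K''$, where $F^0$ denotes the top Hodge piece.

\emph{Step 1: flatness along $D'$.} Fix $s_0\in\tilde S$, with image $\tau''\in D''$. Let $N$ be the connected component through $s_0$ of the fiber of $\tilde S\to D''$. For $w''\in F^0K''_{\tau''}$, consider the linear forms $\nu_s(\,\cdot\otimes w'')$ on $F^0K'_s$, for $s\in N$. If a fixed vector $w'$ lies in $F^0K'_s$ along a connected submanifold of $N$, then $\nu_s(w'\otimes w'')$ is constant there, by \eqref{eqn_horizontal}. So Lemma \ref{lemma_flat} applies locally on $N$. By its uniqueness statement, the local solutions patch to a single element
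\[
c_N\in K'^\vee_\C\otimes(F^0K''_{\tau''})^\vee
\]
that agrees with $\nu_s$ on $F^0K_s$ for all $s\in N$.

\emph{Step 2: monodromy.} The image of $N$ in $S$ is a finite \'etale cover of a dense Zariski open subset of $\Gamma'\backslash D'$. So the stabilizer of $N$ in $\pi_1(S)$ maps onto a subgroup $\Gamma_1\subset\Gamma'$ of finite index. A deck transformation changes the lift $\nu$ by an integral class. Hence for each $\sigma\in\Gamma_1$ there is $l_\sigma\in H^3(X,\Z)$ with
\[
(1-\sigma)c_N=l_\sigma\quad\text{on }K'\otimes F^0K''_{\tau''}.
\]
The group $\Gamma_1$ is Zariski dense in $G'$, so it has no nonzero invariants in $K'^\vee$. Therefore there are finitely many $\sigma_j\in\Gamma_1$ and rational endomorphisms $E_j$ of $K'^\vee$ with $\sum E_j(1-\sigma_j)=1$. It follows that $c_N$ is the restriction of the rational form $\sum(E_j\otimes1)(l_{\sigma_j}|_K)\in K^\vee$.

\emph{Step 3: conclusion.} We have shown that for each $s\in\tilde S$, some rational $c\in K^\vee$ agrees with $\nu_s$ on $F^0K_s$. For a fixed $c$, this is a closed analytic condition on $s$. Since $K^\vee$ is countable and $\tilde S$ is connected, one $c$ works for all $s$.

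As $K$ is irreducible, $F^{-1}K$ is spanned by $F^0K$ and its derivatives along $D$. Differentiating and using \eqref{eqn_horizontal}, we get $\nu_s=c$ on $F^{-1}K_s$. Both $\nu_s^\R$ and $c$ are real, so $\nu^\R_s|_K=c$.
\end{proof}

\section{Failure of the integral Hodge conjecture}\label{sec_failure}

\subsection{A criterion}
The two preceding sections combine to give a necessary condition for algebraicity that involves only the lattice.

\begin{theorem}\label{thm_criterion}
In case \textup{(I)} or \textup{(II)}, let $z$ be a $G$-invariant integral $4$-form on $U$. Suppose that there is an integral combination $C$ of admissible tori with
\[
[C]=0\qquad\text{and}\qquad\chi(C)\ne0 .
\]
Then $z$ is a Hodge class that is not algebraic on the very general $X_t$.
\end{theorem}

\begin{proof}
The class $z$ is Hodge because it is $G$-invariant. If the conclusion fails, then $z$ is algebraic on every $X_t$, by (F1). Using the relative Hilbert scheme, we find a cover $S$ as in Section \ref{sec_constant} and a family of cycles $Z_s=\sum m_iZ_{i,s}$ over $S$ with class $z$. After shrinking $S$ and passing to a further cover, we may assume that each family $Z_{i,s}$ has a simultaneous resolution that is smooth and projective over $S$.

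Let $T$ be an admissible torus. By Lemma \ref{lemma_admissible}(2), the number $\lk(Z_s,T)$ is defined for all $s\in\tilde S$. Along a path from $s_0$ to $s$, the resolutions are differentiably trivial, so $Z_s-Z_{s_0}$ bounds the chain $\Xi_s$ that they sweep out. Since $[\Xi_s]$ varies continuously, so does $\lk(Z_s,T)$, by Lemma \ref{lemma_lk}(2).

The cycles $Z_s-(-1)_*Z_s$ are homologically trivial, and Lemma \ref{lemma_lk}(3) gives
\[
2\,\lk(Z_s,T)=\lk\big(Z_s-(-1)_*Z_s,\,T\big).
\]
The right side is constant by Proposition \ref{prop_constant}. By continuity, $\lk(Z_s,T)$ is constant as well.

Now apply Proposition \ref{prop_estimate} with the metric $|\cdot|_t$, where $t$ is the image of $s$. By Wirtinger's theorem,
\[
\operatorname{mass}(Z_s)\le\sum_i|m_i|\int_{Z_{i,s}}\theta^{[g-2]},\qquad\operatorname{vol}(X)=\int_X\theta^{[g]} ,
\]
and the right sides do not depend on $s$. The points $t$ are dense in $D$, so Lemma \ref{lemma_admissible}(1) shows that the bound can be made arbitrarily small. Hence $\lk(Z_s,T)=0$.

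This holds for every admissible $T$, so $\lk(Z_s,C)=0$. But $\lk(Z_s,C)=\chi(C)\ne0$ by Lemma \ref{lemma_lk}(1), a contradiction.
\end{proof}

\subsection{Proof of the main theorem}
Let $U$ be the lattice of Section \ref{subsec_lattice}, with $g\ge4$, and let $z=\theta^{[2]}$. We are in case (I). With Notation \ref{notation}, define
\[
C=\sum_{i=1}^3\Big(T(\alpha_i,\ \gamma_i+e,\ \beta_{i+1}+f)-T(\alpha_i,\gamma_i,f)-T(\alpha_i,e,\beta_{i+1})\Big).
\]

\begin{lemma}\label{lemma_nine}
These nine tori are admissible, $[C]=0$, and $\chi(C)=\frac{n+1}{2}$.
\end{lemma}

\begin{proof}
The vector $\alpha_i$ is orthogonal to $\gamma_i$, $e$, $\beta_{i+1}$ and $f$. We also have $\theta(\gamma_i,f)=\theta(e,\beta_{i+1})=0$ and
\[
\theta(\gamma_i+e,\beta_{i+1}+f)=-1+1=0 .
\]
So the tori are admissible. By \eqref{eqn_u} and $\beta=n\gamma-\alpha$,
\begin{align*}
[C]&=\sum_i\alpha_i\wedge\gamma_i\wedge\beta_{i+1}+\sum_i\alpha_i\wedge e\wedge f\\
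&=n\sum_i\alpha_i\wedge\gamma_1\wedge\gamma_2+\sum_i\alpha_1\wedge\alpha_2\wedge\gamma_i+\sum_i\alpha_i\wedge e\wedge f=0 .
\end{align*}

We now repeat this computation for $\chi$. When $\chi(\alpha_i,\gamma_i+e,\beta_{i+1}+f)$ is expanded by \eqref{eqn_cocycle}, every correction term vanishes, since $\alpha_i$ is orthogonal to the other three arguments of $z$. Thus
\[
\chi(C)=\sum_i\chi(\alpha_i,\gamma_i,\beta_{i+1})+\sum_i\chi(\alpha_i,e,f).
\]
The relevant values of $z$ are
\[
z(\alpha_1,\alpha_2,e,f)=n,\qquad z(\alpha_1,\alpha_2,\gamma_1,\gamma_2)=-1 .
\]
By \eqref{eqn_three}, the second sum is $\frac n2$. For the first sum, \eqref{eqn_cocycle} and \eqref{eqn_u} give
\[
\chi(\alpha_i,\gamma_i,n\gamma_{i+1}-\alpha_{i+1})=n\,\chi(\alpha_i,\gamma_1,\gamma_2)+\chi(\alpha_1,\alpha_2,\gamma_i)+\tfrac n2 .
\]
Summing over $i$ and using \eqref{eqn_three} twice, we obtain $\frac n2+\frac12+\frac{3n}2$, which is $\frac12$ modulo $\Z$.
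\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Since $n=d_a$ is even, $\chi(C)=\frac12$. By Theorem \ref{thm_criterion}, the class $\theta^{[2]}$ is not algebraic on the very general $X_t$. By (F4), neither is $\theta^{[g-1]}$. The statement on the index follows from Proposition \ref{prop_lattice}, because $2\theta^{[2]}$ is algebraic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_question}]
The product $A'\times B'$ is a very general member of $\cN_{4,(1,1)}$, so Theorem \ref{thm_odd} applies to it. Now take $\delta=(1,2)$, and choose unimodular lattices in $V_A$ and $V_B$. They define principally polarized surfaces $A'_t$ and $B'_t$, and every pair of such surfaces occurs for some $t$. The fourfold $X_t$ is isogenous to $A'_t\times B'_t$, and Theorem \ref{thm_main} applies to it when the pair is very general.
\end{proof}

\begin{remark}
Lemma \ref{lemma_nine} also holds for $a=1$ and $b=2$, where $\theta^{[2]}$ is algebraic by (F2). So the hypothesis $g\ge4$ cannot be dropped. It enters only through Lemma \ref{lemma_admissible}(3), which is what makes the normal function constant.
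\end{remark}

\section{Another counterexample}\label{sec_another}

In this section we prove Theorem \ref{thm_summand}. Let $U_B=H_1(B,\Z)$, and divide the polarization by $d_1$ to get an integral form $\theta_B$. We are in case (II), with $U=U_B\oplus U_B^\vee$ and $X_t=B_t\times\widehat B_t$. Up to sign,
\[
\eta\big((x,\xi),(y,\zeta)\big)=\zeta(x)-\xi(y).
\]
The class $z=\eta^{[2]}$ vanishes when three of its arguments lie in $U_B$, and $z(x,y,\xi,\zeta)=-\langle x\wedge y,\xi\wedge\zeta\rangle$. By Lemma \ref{lemma_chi}, for a fixed $\xi\in U_B^\vee$ the function $\chi(x,y,\xi)$ is bilinear and alternating in $x,y\in U_B$. We may therefore write it as $\chi(p,\xi)$, linear in $p\in\bigwedge^2U_B$, and
\begin{equation}\label{eqn_quadratic}
\chi(p,\xi+\zeta)=\chi(p,\xi)+\chi(p,\zeta)+\tfrac12\langle p,\xi\wedge\zeta\rangle .
\end{equation}

Put $n=d_b/d_1$. The lattice $U_B$ has two mutually orthogonal summands: a plane with basis $e,f$ and $\theta_B(e,f)=1$, and a copy of $M$ on which $\theta_B=n\omega$. Define elements of $U_B^\vee$ by
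\[
\varepsilon=\theta_B(e,\cdot),\qquad\xi_i=\tfrac1n\theta_B(u_i,\cdot),
\]
and let
\begin{align*}
C=\sum_{i=1}^3\Big(&T(u_i+ne,\ u_{i+1}-f,\ \xi_i+\varepsilon)\\
&-T(u_i+e,\ u_{i+1}-nf,\ n\xi_i+\varepsilon)-(n^2-1)\,T(u_i,f,\xi_i)\Big).
\end{align*}

\begin{lemma}\label{lemma_nine2}
These nine tori are admissible, $[C]=0$, and $\chi(C)=\frac{1-n}2$.
\end{lemma}

\begin{proof}
In each triple, the first two vectors are orthogonal, and the third is proportional to the image of the first in $V_B^\vee$. So the tori are admissible. Set
\[
p_i=(u_i+ne)\wedge(u_{i+1}-f),\qquad p_i'=(u_i+e)\wedge(u_{i+1}-nf),\qquad q=u_1\wedge u_2-n\,e\wedge f .
\]
By \eqref{eqn_u},
\[
\sum_ip_i=\sum_ip_i'=3q,\qquad p_i-np_i'-(n^2-1)\,u_i\wedge f=(1-n)q .
\]
Hence $[C]=(1-n)\,q\otimes\sum_i\xi_i=0$.

The forms $\xi_i$ and $\varepsilon$ both vanish on $u_i$ and on $e$, so $\xi_i\wedge\varepsilon$ pairs to zero with $p_i$ and $p_i'$. Thus \eqref{eqn_quadratic} produces no correction terms when we separate $\xi_i$ from $\varepsilon$. The same two identities then give
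\[
\chi(C)=(1-n)\sum_i\chi(q,\xi_i)=\frac{1-n}2\,\langle q,\xi_1\wedge\xi_2\rangle=\frac{1-n}{2},
\]
where the middle equality follows from \eqref{eqn_quadratic} and $\sum\xi_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_summand}]
Since $n$ is even, Lemma \ref{lemma_nine2} and Theorem \ref{thm_criterion} show that $\eta^{[2]}$ is not algebraic.

Suppose that $(J,\theta_J)$ is a product of Jacobians, and that $i:B\to J$ and $p:J\to B$ are homomorphisms with $p\circ i=\mathrm{id}$. Identify $\widehat J$ with $J$. Its Poincar\'e class is
\[
\eta_J=(\mathrm{pr}_1+\mathrm{pr}_2)^*\theta_J-\mathrm{pr}_1^*\theta_J-\mathrm{pr}_2^*\theta_J ,
\]
so $\eta_J^{[2]}$ is algebraic by (F2) and \eqref{eqn_sum}. Its pullback under $i\times\widehat p$ is $\eta^{[2]}$, a contradiction.
\end{proof}

\appendix
\section{Flat sections over Siegel space}\label{sec_appendix}

The following lemma was used in Proposition \ref{prop_constant}. It amounts to exactness at the first step of the dual Bernstein--Gelfand--Gelfand complex; compare \cite[Chapter VI]{FC90}. We give a direct proof.

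Let $K$ be the irreducible representation of $\Sp_{2m}(\C)$ with highest weight $(\lambda_1,\dots,\lambda_k,0,\dots,0)$, where $\lambda_k>0$ and $1\le k<m$. For an isotropic $k$-frame $w=(w_1,\dots,w_k)$ in $\C^{2m}$, let
\[
v(w)=\bigotimes_{j=1}^k(w_1\wedge\dots\wedge w_j)^{\otimes(\lambda_j-\lambda_{j+1})}\in K
\]
be the associated highest weight vector. A symmetric matrix $\tau$ defines the Lagrangian $F_\tau=\{(u,\tau u):u\in\C^m\}$. The top Hodge piece $F^0K_\tau$ is spanned by the vectors $v(w)$ with $w$ in $F_\tau$.

\begin{lemma}\label{lemma_flat}
Let $\Omega$ be an open ball of symmetric matrices, and let $\varphi_\tau$, for $\tau\in\Omega$, be a holomorphic family of linear forms on $F^0K_\tau$. Assume that for every $v\in K$, the function $\varphi_\tau(v)$ is constant on each connected submanifold along which $v\in F^0K_\tau$. Then there is a unique $c\in K^\vee$ that restricts to $\varphi_\tau$ for all $\tau\in\Omega$.
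\end{lemma}

\begin{proof}
For a $k$-frame $u=(u_1,\dots,u_k)$ in $\C^m$, let $w(\tau,u)$ be the isotropic frame formed by the vectors $(u_i,\tau u_i)$. Set
\[
\Phi(\tau,u)=\varphi_\tau\big(v(w(\tau,u))\big).
\]
This function is holomorphic in $\tau$ and polynomial in $u$. By hypothesis, its derivative in the direction of a symmetric matrix $\xi$ vanishes whenever $\xi u_1=\dots=\xi u_k=0$.

Expand $\Phi=\sum_j\Phi_j$ around the center $\tau_0$ of $\Omega$, with $\Phi_j$ homogeneous of degree $j$ in $\tau-\tau_0$. Each $\Phi_j$ is a polynomial and satisfies the same differential condition. So it depends only on $w(\tau,u)$, where $\tau$ now ranges over all symmetric matrices. Under triangular changes of frame, it transforms in the same way as $v(w)$.

Let $\mathcal Y$ be the variety of isotropic flags $E_1\subset\dots\subset E_k$ with $\dim E_i=i$. Let $\mathcal L$ be the line bundle on $\mathcal Y$ dual to the bundle of highest weight lines. We have shown that $\Phi_j$ defines a regular section of $\mathcal L$ over the open set where $E_k$ meets $0\oplus\C^m$ trivially.

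The isotropic $k$-planes containing a given line have codimension $2m-k$ among all isotropic $k$-planes, and the lines in $0\oplus\C^m$ form a family of dimension $m-1$. So the complement of this open set has codimension at least $m-k+1\ge2$, and the section extends to $\mathcal Y$. By the Borel--Weil theorem, $H^0(\mathcal Y,\mathcal L)=K^\vee$. Hence
\[
\Phi_j(\tau,u)=c_j\big(v(w(\tau,u))\big)
\]
for some $c_j\in K^\vee$. The right side has degree at most $\sum\lambda_i$ in $\tau$, so only finitely many $\Phi_j$ are nonzero. The sum $c$ of the corresponding $c_j$ restricts to $\varphi_\tau$.

The flags arising from $\tau\in\Omega$ form an open subset of $\mathcal Y$, so their highest weight vectors span $K$. This proves uniqueness.
\end{proof}

\begin{thebibliography}{EGFS25}

\bibitem[AGZ26]{AGZ26} D. Arapura, F. Greer and Y. Zhang, \emph{Failure of the invariant cycle theorem over $\Z$}, arXiv:2602.07302.

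\bibitem[BdGF23]{BdGF23} T. Beckmann and O. de Gaay Fortman, \emph{Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, Compos. Math. 159 (2023); arXiv:2202.05230.

\bibitem[BL04]{BL04} C. Birkenhake and H. Lange, \emph{Complex abelian varieties}, second edition, Springer, 2004.

\bibitem[Bor13]{Bor13} P. Bor\'owka, \emph{Non-simple principally polarised abelian varieties}, arXiv:1307.6591.

\bibitem[CS85]{CS85} J. Cheeger and J. Simons, \emph{Differential characters and geometric invariants}, in Geometry and topology, Lecture Notes in Math. 1167, Springer, 1985.

\bibitem[Deb88]{Deb88} O. Debarre, \emph{Sur les vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier en codimension 3}, Duke Math. J. 57 (1988).

\bibitem[EGFS25]{EGFS25} P. Engel, O. de Gaay Fortman and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

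\bibitem[EHK+26]{EHK26} P. Engel, J. Hotchkiss, K. Kemboi, L. Marquand, A. Perry and S. Schreieder, \emph{Open problems in algebraic geometry arising from AI-assisted exploration}, in Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[FC90]{FC90} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fed69]{Fed69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Gra04]{Gra04} C. Grabowski, \emph{On the integral Hodge conjecture for 3-folds}, Ph.D. thesis, Duke University, 2004.

\bibitem[Gre89]{Gre89} M. Green, \emph{Griffiths' infinitesimal invariant and the Abel--Jacobi map}, J. Differential Geom. 29 (1989).

\bibitem[GH85]{GH85} P. Griffiths and J. Harris, \emph{On the Noether--Lefschetz theorem and some remarks on codimension-two cycles}, Math. Ann. 271 (1985).

\bibitem[Har83]{Har83} B. Harris, \emph{Harmonic volumes}, Acta Math. 150 (1983).

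\bibitem[Mar25]{Mar25} E. Markman, \emph{Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds}, arXiv:2502.03415.

\bibitem[Nor93]{Nor93} M. Nori, \emph{Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. 111 (1993).

\bibitem[OU73]{OU73} F. Oort and K. Ueno, \emph{Principally polarized abelian varieties of dimension two or three are Jacobian varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 20 (1973).

\bibitem[Voi03]{Voi03} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[Voi22]{Voi22} C. Voisin, \emph{Cycle classes on abelian varieties and the geometry of the Abel--Jacobi map}, arXiv:2212.03046.

\end{thebibliography}

\end{document}
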